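\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\bB}{\mathbb B}
\newcommand{\bC}{\mathbb C}
\newcommand{\bR}{\mathbb R}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\cO}{\mathcal O}
\newcommand{\cA}{\mathcal A}
\newcommand{\cH}{\mathcal H}
\newcommand{\fg}{\mathfrak g}
\newcommand{\eps}{\epsilon}
\newcommand{\db}{\bar\partial}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ad}{Ad}

\begin{document}
\title[Obstruction flat boundaries in Stein surfaces]{Strictly pseudoconvex domains in Stein surfaces with obstruction flat, nowhere spherical boundary}
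\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the strong Ramadanov conjecture fails in Stein surfaces: {\it there is a smoothly bounded strictly pseudoconvex domain in a parallelizable Stein surface whose boundary is obstruction flat and nowhere spherical.} The domain is obtained by filling the two cusps of a complex hyperbolic orbifold in incompatible ways, perturbing the boundary, and passing to a finite cover.
\end{abstract}
\maketitle

\section{Introduction}

A strictly pseudoconvex hypersurface in a complex surface carries two basic local invariants. One is Cartan's tensor $Q$, which vanishes at the umbilical points and vanishes identically exactly when the hypersurface is (locally) spherical. The other is the obstruction function $\cO$, a double divergence of $Q$. If $\cO\equiv0$, the hypersurface is called \emph{obstruction flat}. We consider the following question:
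\smallskip

{\it If a smoothly bounded strictly pseudoconvex domain in a Stein surface has obstruction flat boundary, must the boundary be spherical?}
\smallskip

Chern and Moser \cite{CM} asked whether compactness forces $Q$ to vanish somewhere. Ebenfelt, Son and Zaitsev \cite{ESZ} showed that it does not, using Grauert tubes over a flat torus in $\bC^2$, and Wang and Yue \cite{WY} recently found strictly convex examples. The question above asks instead whether a natural global equation forces $Q$ to vanish everywhere. That equation has three meanings. It says that the Cheng--Yau solution of Fefferman's Monge--Amp\`ere equation is smooth up to the boundary \cite{CY,LM,Gr1}. It says that the logarithmic coefficient of the Bergman kernel vanishes on the boundary \cite{Gr2}. It also says that the boundary is critical for the Burns--Epstein invariant under motions in the surface \cite{CL90,CE1}.

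For domains in $\bC^2$, an affirmative answer is known as the strong form of Ramadanov's conjecture; see \cite[Section 2]{CE1}. Locally the answer is negative \cite{Gr1}, but the published global results are all positive. They cover compact CR manifolds with an infinitesimal symmetry \cite{Eb,CE1}, domains with an approximately tangent holomorphic vector field \cite{CE2}, abstract CR structures near the sphere \cite{CE3}, and real ellipsoids \cite{GKLS}. To our knowledge, the literature contains no compact obstruction flat CR three-manifold that is not spherical, embeddable or otherwise. Our result gives one that bounds a smooth Stein surface.

\begin{theorem}\label{T:main}
There are a Stein surface $Y$ with trivial holomorphic tangent bundle and a strictly pseudoconvex domain $X\Subset Y$ with smooth boundary, such that $\partial X$ is obstruction flat and no nonempty open subset of $\partial X$ is spherical.
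\end{theorem}

\begin{remark} Two comments on the scope of the theorem are in order.
\begin{itemize}
\item[(a)] The Stein condition is a strong one. On a Stein domain every infinitesimal deformation of the complex structure comes from moving the boundary. Thus $X$ is critical for the Burns--Epstein invariant among \emph{all} deformations of its complex structure.
\item[(b)] We do not claim that $X$ embeds in $\bC^2$, and the question for domains in $\bC^2$ itself is not settled here. The theorem shows that a proof for $\bC^2$ must use more than Stein theory and the existence of a holomorphic frame.
\end{itemize}
\end{remark}

The idea is to construct a Stein domain that is very nearly a ball quotient, but has no spherical boundary nearby. We start from a quotient of the ball with two cusps, each modelled on a Grauert tube over a hyperbolic cusp. Closing a cusp by a cone point of order $N$ prescribes the length of a certain geodesic segment. The two cusps prescribe the length of the \emph{same} segment, so different orders are incompatible. For large orders the mismatch is small, and a nearby critical point of the Burns--Epstein invariant exists. The filling is modelled on Schwartz's spherical CR Dehn surgery \cite{Sch}, and the plan of perturbing an approximate solution on Anderson's Dehn filling of Einstein metrics \cite{An}. Related complex hyperbolic polygon groups were studied by Granier \cite{Gra}.

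Section \ref{S:sphere} contains estimates on the sphere, and Section \ref{S:noncompact} describes the cusped model. The cusps are filled in Section \ref{S:compact}. In Section \ref{S:uniform} we prove estimates that are uniform in the orders of the fillings, and in Section \ref{S:proof} we deduce Theorem \ref{T:main}. A refined question is posed in Section \ref{S:concluding}.

\section{The linearized problem on the sphere}\label{S:sphere}

Let $M$ be a strictly pseudoconvex hypersurface in a complex surface. Fix a contact form $\theta$, regarded as a $(1,0)$-form along $M$. Let $T$ be its Reeb field and $Z$ a unit $(1,0)$ field tangent to $M$. We give $Z,\bar Z$ order one and $T$ order two. We write $\|\cdot\|_m$ for the norm of the resulting Folland--Stein space $S^m$, and $\|\cdot\|=\|\cdot\|_0$. The ordinary Sobolev and $C^s$ norms are $\|\cdot\|_{(s)}$ and $|\cdot|_s$. Let $\bB\subset\bC^2$ be the unit ball, $G=PU(2,1)$, and $\fg=\mathfrak{su}(2,1)$. We use the following standard facts; see \cite{CL90,CL95,CE1,CE2}.

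(1) For every complex function $u$ there is a unique $(1,0)$ field $\xi_u$ along $M$ such that $\theta(\xi_u)=u$ and $Du:=\db_b\xi_u$ takes values in $T^{1,0}M$. In a suitable frame, $D=\bar Z^2+$ lower order terms. The fields $\xi_u$ with $Du=0$ are exactly the CR vector fields. Moving $M$ with velocity $\xi_u+\bar\xi_u$ preserves the contact structure and changes the CR structure by the deformation tensor $Du$. For real $u$ this motion is tangential, with contact Hamiltonian $u$. For $u=iv$ with $v$ real, its normal component is $v$.

(2) We regard $Q$ as a deformation tensor, namely a multiple of the gradient of the Burns--Epstein invariant. Then $\cO=-iD^*Q$ is real, and is the obstruction function up to a nonzero constant. In particular,
\begin{equation}\label{cokernel}
\int_M\cO u=0\quad\text{whenever }Du=0 .
\end{equation}

(3) The linearization $Q'$ of $Q$ is a real-linear operator of order four. Put $H(\phi)=\re\la Q'\phi,\phi\ra$. If $M$ is spherical, then $Q'$ is symmetric and $H$ does not depend on $\theta$. In that case $Q'\phi=0$ if and only if locally $\phi=Dg$ with $g$ real, also for distributions (the deformation complex is a resolution, see \cite{Cap}). On a connected open subset of $S^3$, the real solutions of $Dg=0$ are the Hamiltonians of the elements of $\fg$, and we identify the two. The operator $D$ is subelliptic on real functions. With the open mapping theorem, it follows that for connected open sets $U'\Subset U\subset S^3$ and real $g$,
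\begin{equation}\label{localKorn}
\inf_{\eta\in\fg}\|g-\eta\|_{m+2,U'}\lesssim\|Dg\|_{m,U},\qquad m\ge0.
\end{equation}

(4) On $S^3=\{|\zeta_1|^2+|\zeta_2|^2=1\}$ take $\bar Z=\zeta_2\partial_{\bar\zeta_1}-\zeta_1\partial_{\bar\zeta_2}$. Then $D=\bar Z^2$ and, after normalizing $Q$ by a real constant,
\[
Q'\phi=P\phi-\bar Z^4\bar\phi,\qquad P=(p-2)(p-3)(q+3)(q+4)\ \text{ on }\cH_{p,q},
\]
where $\cH_{p,q}$ are the spherical harmonics of bidegree $(p,q)$; see \cite{CL95,CE3}.

Throughout, $\Pi$ is the orthogonal projection onto $\ker D$.

\begin{lemma}\label{L:sphere}
On $S^3$ we have $H\ge0$, and for each $\phi$ there is a real $g$ with $\|\phi-Dg\|_2^2\lesssim H(\phi)$. For real $v$ we have $\|v\|_4^2\lesssim H(D(iv))+\|\Pi v\|_4^2$.
\end{lemma}

\begin{proof}
The kernel of $D$ is $\bigoplus_{q\le1}\cH_{p,q}$, and its range is $\bigoplus_{p\ge2}\cH_{p,q}$. Hence $\phi=\phi_0+Dg+D(iv)$, where $\phi_0\in\bigoplus_{p\le1}\cH_{p,q}$, the functions $g,v$ are real, and $v\in\bigoplus_{p,q\ge2}\cH_{p,q}$. Since $PD=\bar Z^4Z^2$,
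\[
H(\phi)=\la P\phi_0,\phi_0\ra+2\sum_{p,q}\frac{(p+2)!\,(q+2)!}{(p-2)!\,(q-2)!}\|v_{p,q}\|^2 .
\]
The claims follow because $\|\cdot\|_m^2\asymp(p+1)^m(q+1)^m\|\cdot\|^2$ on $\cH_{p,q}$.
\end{proof}

Let $G_0\cong SO(2,1)_0$ be the subgroup of $G$ preserving the real plane $\{\zeta_2=\bar\zeta_1\}$ and its orientation. Let $\Lambda_0\subset S^3$ be the boundary circle of this plane, and put
\[
r^2=|1-2\zeta_1\zeta_2|,\qquad \varrho_*=(1-|\zeta|^2)/r^2 .
\]
On $S^3$, $r$ is comparable to the Carnot distance from $\Lambda_0$. The function $\varrho_*$ is $G_0$-invariant, and so is the contact form $\theta_*=r^{-2}\theta$. The group $G_0$ acts transitively on $S^3\setminus\Lambda_0$ and cocompactly on $\overline\bB\setminus\Lambda_0$. We mark norms taken with respect to $\theta_*$ by a star. Thus $\|\phi\|_*^2=\int|\phi|^2r^{-4}$ for a deformation tensor, and $\|g\|_*^2=\int|g|^2r^{-8}$ for a Hamiltonian. The rotations $(e^{i\alpha}\zeta_1,e^{-i\alpha}\zeta_2)$ belong to $G_0$. Let $\sigma_n$ be the rotation with $\alpha=2\pi/n$.

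\begin{lemma}\label{L:hardy}
{\rm(a)} If $g$ is real and compactly supported in $S^3\setminus\Lambda_0$, then $\|g\|_*\lesssim\|Dg\|_{2,*}$.

{\rm(b)} If $\phi$ is smooth on $S^3$ and $\sigma_n$-invariant, there is a real $\sigma_n$-invariant $g$ with
\[
\int_{r\ge1/n}|\phi-Dg|^2r^{-4}\le CH(\phi),
\]
where $C$ is independent of $n$.
\end{lemma}

\begin{proof}
Let $\nabla$ be the horizontal gradient. For smooth $u$ we have the Hardy inequalities
\begin{equation}\label{H1}
\int|u|^2r^{-2}\lesssim\|u\|_1^2,\qquad \|u\|_{L^2(\Lambda_0)}\lesssim\|u\|_2,
\end{equation}
\begin{equation}\label{H2}
\int|u|^2r^{-s}\lesssim\int|\nabla u|^2r^{2-s}\quad\text{if $s>3$ and }u|_{\Lambda_0}=0.
\end{equation}
To see this, fix a $\theta_*$-unit ball $B_k$ in the shell $r\asymp2^{-k}$. Average $u$ over each rotated copy of $B_k$, and let $a_k$ be the quadratic mean of these averages. Let $b_k$ be the quadratic mean of $r|\nabla u|$ over a slightly larger shell. The Poincar\'e inequality \cite{Je}, applied along chains of boundedly many unit balls, gives $|a_{k+1}-a_k|\lesssim b_k$. It also bounds the quadratic mean of $u$ on the shell by $C(a_k+b_k)$. The shell has volume $\asymp2^{-3k}$. We now sum the differences from $k=0$ for \eqref{H1}, and from $k=\infty$ for \eqref{H2}.

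(a) These inequalities give $\|g\|_*\lesssim\|g\|_4$, and clearly $\|Dg\|_2\lesssim\|Dg\|_{2,*}$. It remains to show $\|g\|_4\lesssim\|Dg\|_2$. If this failed, \eqref{localKorn} would produce in the limit a nonzero $\eta\in\fg$ with $\|\eta\|_*<\infty$. Such $\eta$ form a finite dimensional unitary representation of $G_0$, which must be trivial. So $r^{-2}\eta$ is constant. Since $\theta_*$ has infinite volume, $\eta=0$, a contradiction.

(b) Choose $g$ by Lemma \ref{L:sphere} and average it over the powers of $\sigma_n$. Write $\phi-Dg=\beta_0+\beta_1$, where $\beta_0$ is the average over all rotations. Then $\beta_0$ equals a constant $c$ on $\Lambda_0$, and $|c|^2\lesssim H(\phi)$ by \eqref{H1}. On $\Lambda_0$ we have $D(2\re c\bar\zeta_1\bar\zeta_2)=-c$. So we may correct $g$ to make $c=0$, and then $\int|\beta_0|^2r^{-4}\lesssim\|\beta_0\|_2^2$.

The $T$-component of the rotation field is a multiple of $|\zeta_1|^2-|\zeta_2|^2=O(r)$. Wirtinger's inequality along the orbits therefore gives
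\[
\int_{r\ge1/n}\frac{|\beta_1|^2}{r^4}\lesssim\int_{r\ge1/n}\frac{|\nabla\beta_1|^2+r^2|T\beta_1|^2}{n^2r^4}\lesssim\|\beta_1\|_2^2 .\qedhere
\]
\end{proof}

Next we show that the positivity of $H$ descends to quotients. We normalize the distance in $\bB$ by $\operatorname{dist}(0,z)=\operatorname{artanh}|z|$, and put $\ell(x)=\operatorname{dist}(0,x0)$ for $x\in G$. Haar measure then grows like $e^{4\ell}$.

\begin{proposition}\label{P:positive}
Let $\Gamma\subset G$ be a discrete group acting freely and properly on an open set $\Omega\subset S^3$. Suppose that $\sum_{\gamma\in\Gamma}e^{-s\ell(\gamma)}<\infty$ for some $s<4$. Then $H(\phi)\ge0$ for every smooth compactly supported $\phi$ on $\Omega/\Gamma$.
\end{proposition}

\begin{proof}
Write $H(\cdot,\cdot)$ for the polarization of $H$ on $S^3$. We first claim that for smooth $\phi$ and $e$,
\begin{equation}\label{decay}
|H(x\phi,e)|\lesssim(1+\ell(x))e^{-4\ell(x)},\qquad x\in G.
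\end{equation}
By the Cartan decomposition, we may assume that $x$ is a Heisenberg dilation by $\lambda=e^{-\ell(x)}$. In Heisenberg coordinates $y$, the transformation law of $Q$ gives $|Q'(x\phi)|\lesssim\lambda^4(\lambda+|y|)^{-8}$. The Taylor polynomial of $e$ of weighted degree three is killed by $Q'$, so it is locally of the form $Dg$ with $g$ real. Subtracting some $Dg$ from $e$ does not change $H(x\phi,e)$. We may thus assume $|e|\lesssim\min(|y|,1)^4$, and integration gives \eqref{decay}.

The complexified completion of $C^\infty/\ker H$ is a unitary representation of $G$. It has finite length, since it comes from a quotient of a sum of two principal series. By \eqref{decay}, its irreducible summands are square integrable. Choose a smooth vector $e_i\ne0$ in each. The Schur orthogonality relations \cite[Chapter IX]{Kn} give constants $c_i>0$ with
\[
H(\phi,\phi')=\sum_ic_i\int_GH(x\phi,e_i)\overline{H(x\phi',e_i)}\,dx .
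\]

Now write a compactly supported tensor on $\Omega/\Gamma$ as $\phi=\sum_\gamma\gamma\phi_0$, with $\phi_0$ compactly supported in $\Omega$. Put $F_i(x)=H(x\phi_0,e_i)$. Then
\[
H(\phi)=\sum_\gamma H(\gamma\phi_0,\phi_0)=\sum_ic_i\int_{G/\Gamma}\Big|\sum_\gamma F_i(x\gamma)\Big|^2dx\ge0 .
\]
The unfolding is justified by absolute convergence. Indeed, for $2<s'<4$ the convolution of $e^{-s'\ell}$ with itself is $O((1+\ell)e^{-s'\ell})$, and we may take $s'>s$.
\end{proof}

\section{The noncompact model}\label{S:noncompact}

Let $G_8\subset SU(2)$ be the quaternion group generated by
\[
A_1(z_1,z_2)=(-z_2,z_1),\qquad A_2(z_1,z_2)=(iz_2,iz_1).
\]
For $p\in\bB$, let $R_p\in G$ be the geodesic symmetry at $p$. Its lift to $SU(2,1)$ has eigenvalue $1$ on the vector $(1,p)$ and $-1$ on the orthogonal complement. Hence
\begin{equation}\label{trace}
\tr(A_jR_p)=\frac{2(1-\la A_jp,p\ra)}{1-|p|^2}-1,
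\end{equation}
where $\la A_1p,p\ra=2i\im(p_1\bar p_2)$ and $\la A_2p,p\ra=2i\re(p_1\bar p_2)$. Put
\[
a=1/\sqrt2,\qquad R=R_{(a,0)},\qquad \gamma_j=A_jR,\qquad \Gamma=\la G_8,R\ra .
\]

The closed half-space of points nearer to $R0$ than to $0$ is
\[
W=\{z\in\overline\bB\colon|3-2\sqrt2\,z_1|\le1\}.
\]
On $W$ we have $|\arg z_1|<\pi/4$ and $|z_1|\ge a$, with equality only for $z_1=a$. So the eight caps $AW$, $A\in G_8$, are disjoint except for sixteen tangencies on the torus $|z_1|=|z_2|=a$. These form the two $G_8$-orbits of $q_1=(a,a)$ and $q_2=(a,ia)$. Since $R(a,z_2)=(a,-z_2)$, the map $\gamma_j$ fixes $q_j$. It carries the exterior of $W$ into the other cap $A_jW$ through $q_j$. By \eqref{trace} it has trace $3$, so it is a parabolic isometry of the real plane that it preserves ($\bR^2$ for $j=1$, and $\bR\times i\bR$ for $j=2$).

By the ping-pong lemma, $\Gamma=G_8*\la R\ra$ is discrete, and the closed exterior $F$ of the caps is the Dirichlet domain of the orbit $\Gamma0$. Let $\Omega$ be the union of the translates of $F\cap S^3$, with the tangency points removed. The set $\Omega$ is open. It is also connected, because every point of $F\cap S^3$ can be joined within it to the torus by changing $|z_1|$ and $|z_2|$. The group $\Gamma$ acts freely on $\Omega$. Put
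\[
X_\infty=\bB/\Gamma,\qquad M_\infty=\Omega/\Gamma,\qquad \overline X_\infty=X_\infty\cup M_\infty .
\]

For each $j$, choose coordinates $(z,w)$ with $q_j$ at infinity in which
\[
\bB=\{\re w>(\im z)^2\},\qquad\gamma_j(z,w)=(z+1,w),
\]
and the invariant real plane is $\{\im z=0,\ w>0\}$. (The usual Siegel coordinates are $(z,w+z^2/2)$.) Put
\[
t=\tfrac12\log|w|,\qquad\varrho=\frac{\re w-(\im z)^2}{|w|}.
\]
The function $\varrho$ is the function $\varrho_*$ attached to this real plane. Near $q_j$, the set $F$ coincides with the Dirichlet domain of $\la\gamma_j\ra$. Hence for large $t_0$ the two sets $\{t>t_0\}/\la\gamma_j\ra$ embed in $\overline X_\infty$ with compact complement. We call them the \emph{cusps}. We extend $t$ to a smooth function on $\overline X_\infty$, and $\varrho$ to a defining function that is positive inside. We use the contact form given by $\varrho$.

The group $\Gamma$ is geometrically finite, and its Poincar\'e series converges at $s=4$ because $\Omega\ne\emptyset$. A geometrically finite group whose critical exponent exceeds those of its parabolic subgroups diverges at that exponent \cite[Th\'eor\`eme A]{DOP}. So the critical exponent is less than $4$. By Proposition \ref{P:positive} and density,
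\begin{equation}\label{Hpos}
H\ge0\quad\text{on }S^2(M_\infty).
\end{equation}

\begin{lemma}\label{L:psh}
There is a smooth strictly plurisubharmonic function $\psi$ on $\overline X_\infty$ that equals $e^{-C\varrho}+\mathrm{const}$ for large $t$. The set $\Lambda=S^3\setminus\Omega$ is polynomially convex.
\end{lemma}

\begin{proof}
Lift $\overline\bB\setminus\Lambda_0$ to the quadric $Z_0^2-Z_1^2-Z_2^2=1$, where $\varrho_*=|Z_0|^2-|Z_1|^2-|Z_2|^2$. The Levi form of $-\varrho_*$ is positive definite where $\varrho_*>0$. Where $\varrho_*=0$ it is semidefinite, and its null vector $\bar Z$ is not killed by $\partial\varrho_*$. So for large $C$ the function $\rho=e^{-C\varrho}$ is strictly plurisubharmonic outside a compact set $K_0\subset X_\infty$, uniformly in the cusps.

The exhaustion $t-\log(1-\rho)$ is strictly plurisubharmonic outside a compact set. A finite cover of $X_\infty$ is an aspherical K\"ahler manifold with free fundamental group, so it contains no compact curve. By Grauert's theorem it is Stein. Hence $X_\infty$ carries a strictly plurisubharmonic function $\psi_2$.

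Choose $c$ with $\max_{K_0}\rho<c<1$. Let $\eta(t)$ increase slowly from $0$ to $1$ far out in the cusps. A regularized maximum $\psi_1$ of $\rho+\eta(t)$ and $c$ is plurisubharmonic, and strictly so outside a compact subset of $X_\infty$. Take $\psi=\psi_1+\eps\chi\psi_2$, with a suitable cutoff $\chi$ and small $\eps$.

For small $\eps>0$, the function $\psi-\eps t$ is strictly plurisubharmonic and tends to $-\infty$ in the cusps. The polynomial hull $\widehat\Lambda$ is $\Gamma$-invariant and misses $\Omega$. If it met $\bB$, then $\psi-\eps t$ would attain a maximum on $\widehat\Lambda\cap\bB$. This contradicts Rossi's local maximum principle.
\end{proof}

The following rigidity statement uses both cusps.

\begin{proposition}\label{P:rigid}
Let $v$ be a smooth real function on $M_\infty$. Suppose that $\phi=D(iv)$ is square integrable and $Q'\phi=0$. Then $\phi=Dg$ for a smooth real function $g$ on $M_\infty$.
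\end{proposition}

\begin{proof}
Lift everything to $\Omega$. Locally $\phi=Dg$ with $g$ real. So $\xi_{iv-g}$ is a CR vector field, well defined modulo $\fg$. The elements of $\fg$ are polynomial fields of degree at most two. Thus the third holomorphic derivatives of the components of $\xi_{iv-g}$ are single-valued CR functions on $\Omega$. A smooth CR function on the complement of a polynomially convex set in $S^3$ extends holomorphically to $\bB$ \cite{St}. Integrating three times, we get a holomorphic field $\Xi$ on $\bB$, smooth up to $\Omega$, that differs locally from $\xi_{iv-g}$ by a field of degree at most two. Since $\Omega$ is connected, this difference is constant modulo $\fg$, and we subtract it. Then $g=iv-\theta(\Xi)$ is a single-valued real solution of $Dg=\phi$ on $\Omega$.

It remains to show that the cocycle $c(\gamma)=\gamma g-g\in\fg$ is a coboundary. Regard $c$ as an infinitesimal deformation of $\Gamma\subset G$. The derivative of $\tr\gamma_j$ is then $\tr(c(\gamma_j)\gamma_j)$, and we claim that it vanishes.

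Conjugate by the dilation $(z,w)\mapsto(e^tz,e^{2t}w)$, and work on fixed small connected open subsets $U'\Subset U$ of the sphere near $|w|=1$. In this frame $\gamma_j=I+O(e^{-t})$. The set $U$ covers its image in $M_\infty$ $O(e^t)$ times, so $\|\phi\|_{U}=O(e^{t/2})$. By \eqref{localKorn},
\[
c(\gamma_j)=(\Ad\gamma_j-1)\eta_t+O(e^{t/2})\quad\text{for some }\eta_t\in\fg .
\]
The first term on the right is trace-orthogonal to $\gamma_j-I$. Hence
\[
\tr(c(\gamma_j)\gamma_j)=\tr\big(c(\gamma_j)(\gamma_j-I)\big)=O(e^{-t/2}).
\]
The left side does not depend on $t$, which proves the claim.

After adding a coboundary, $c$ vanishes on the finite group $G_8$. The deformation then consists in moving the fixed point $p=(a,0)$ of $R$. By \eqref{trace} and the claim, $|p|$ and $p_2$ are stationary. So $p$ moves as it does under the scalar rotations $e^{i\alpha}I$. These commute with $G_8$, and thus $c$ is a coboundary.
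\end{proof}

\section{The compact fillings}\label{S:compact}

Increase $t_0$ so that $\psi=e^{-C\varrho}+\mathrm{const}$ for $t\ge t_0$. Let $N$ be a large multiple of $4$, and put $N_1=N$ and $N_2=2N$. In the $j$th cusp, set $\kappa=2\pi/N_j$ and
\[
\zeta_1=2^{-1/2}e^{-\kappa^2w+i\kappa z},\qquad\zeta_2=2^{-1/2}e^{-\kappa^2w-i\kappa z}.
\]
This change of variables turns $\gamma_j$ into $\sigma_{N_j}$. For $t$ in a bounded interval we have, with all derivatives,
\[
\frac{r^2}{2\kappa^2}=|w|+O(\kappa^2),\qquad
\varrho_*=\frac{1-e^{-2\kappa^2\re w}\cosh(2\kappa\im z)}{|1-e^{-2\kappa^2w}|}=\varrho+O(\kappa^2).
\]
Use it to glue a neighborhood of $\{t\le t_0+1\}\subset\overline X_\infty$ holomorphically to a neighborhood of the \emph{filling}
\[
\{\zeta\in\overline\bB\colon r^2\ge2\kappa^2e^{2t_0}\}/\la\sigma_{N_j}\ra ,\qquad j=1,2.
\]
On $t_0\le t\le t_0+1$, patch $\varrho$ to $\varrho_*$ and $t$ to $\frac12\log(r^2/2\kappa^2)$ with a fixed cutoff. We keep the names $\varrho$ and $t$, and extend $\psi$ as $e^{-C\varrho}+\mathrm{const}$. The result is a compact complex orbifold $\overline X_N=\{\varrho\ge0\}$ with smooth strictly pseudoconvex boundary $M_N$.

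This orbifold has a finite smooth cover. Let $\mathcal D_j$ be the dihedral group generated by involutions $a_j,b_j$ with $a_jb_j$ of order $N_j$. Define a homomorphism $\Gamma\to G_8\times\mathcal D_1\times\mathcal D_2$ by
\[
A_1\mapsto(A_1,a_1,1),\qquad A_2\mapsto(A_2,1,a_2),\qquad R\mapsto(1,b_1,b_2).
\]
It is injective on $G_8$ and on $\la R\ra$, and the image of $\gamma_j$ has order exactly $N_j$. It therefore defines a smooth Galois cover $\widehat X_N$, in which the fillings lift to subsets of the ball.

The following properties hold uniformly in $N$.
\begin{itemize}
\item[(i)] The closure of $\widehat X_N$ has a neighborhood of fixed width on which $\psi$ is uniformly strictly plurisubharmonic. The metric $i\partial\db\psi$ has bounded geometry there, and $\psi$, $\varrho$ and all their derivatives are bounded. In particular, a slightly larger domain $Y_N$ is Stein.
\item[(ii)] $M_N$ is spherical except where $t_0\le t\le t_0+1$, and there it is $O(N^{-2})$-close to a spherical structure. Hence $|Q|_s+|\cO|_s\le C_sN^{-2}$.
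\item[(iii)] For each $\tau$, the part $\{t\le\tau\}$ of $M_N$ converges smoothly to the same part of $M_\infty$.
\item[(iv)] $M_N$ has bounded volume. A unit ball of $\partial\widehat X_N$ covers its image in $M_N$ $O(N)$ times. Hence, for functions on $M_N$,
\begin{equation}\label{sobolev}
\|u\|_{(s)}\lesssim|u|_s\lesssim N^{1/2}\|u\|_{(s+2)} .
\end{equation}
\end{itemize}

For a small real function $f$ on $M_N$, let $M_f$ be its graph in a collar of $M_N$. Let $X_f$ be the domain bounded by $M_f$, and $\widehat X_f\Subset Y_N$ its preimage.

\begin{proposition}\label{P:nonspherical}
For large $N$ and $C^2$-small $f$, the hypersurface $M_f$ is not spherical. Moreover, $Y_N$ has a finite unbranched cover with trivial holomorphic tangent bundle.
\end{proposition}

\begin{proof}
Suppose that $M_f$ is spherical. Its charts define a flat holomorphic projective connection on an inner collar. On the Stein manifold $\widehat X_f$, this connection differs from a global holomorphic projective connection by a holomorphic tensor. It therefore extends by Hartogs' theorem, and the extension is flat and invariant under the deck group. The fundamental group of a Stein surface is generated by boundary loops. So the holonomy of the orbifold $X_f$ lies in $G$.

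We obtain a representation of $\Gamma$ in $G$. In it, each of $G_8$, $R$, $\gamma_1$, $\gamma_2$ fixes a point of $\bC\mathbb P^2$, and acts on the tangent space there as at the corresponding orbifold point. After conjugation, $G_8$ acts in the standard way. The element $R$ is the reflection in a non-null vector of $\bC^{2,1}$. The computation behind \eqref{trace} applies to any such vector and gives
\[
\re\tr(A_1R)=\re\tr(A_2R).
\]
On the other hand, $\tr(A_jR)=\lambda_j(1+2\cos(2\pi/N_j))$ with $\lambda_j^3=1$. For large $N$ this forces $N_1=N_2$, a contradiction.

For the second claim, note that $G_8*\la R\ra$ is rationally acyclic. The quotient of the real plane through $q_j$ by $\la A_j,R\ra$ is a sphere with two cone points and one cusp. In $X_N$ it is closed up by the real disc of the filling. By the Mayer--Vietoris sequence, the two resulting oriented totally real surfaces generate $H_2(X_N;\bQ)$. The first Chern class vanishes on them. So $c_1(Y_N)$ is torsion, and it dies in a finite abelian cover. On a Stein surface, a vector bundle with $c_1=0$ is topologically trivial, hence holomorphically trivial by Grauert's theorem.
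\end{proof}

\section{Uniform estimates}\label{S:uniform}

From now on $N$ is large and $|f|_d\le\delta$, where $d$ is a sufficiently large fixed integer and $\delta$ is small. All constants are independent of $N$ and $f$. Local estimates are summed on the smooth cover, using (i), and are then applied to invariant functions.

We identify $M_f$ with $M_N$ by the contact diffeomorphism obtained from integrating the motion in Section \ref{S:sphere}(1) along the family $M_{sf}$, $0\le s\le1$. By the usual estimates for flows, this diffeomorphism and the induced CR structure differ from those for $f=0$ by $O(|f|_{s+3})$ in $C^s$. Objects attached to $M_f$ carry a subscript $f$. Let $K_f$ be the partial inverse of $D_f$, which is zero on $\ker D_f^*$ and satisfies $K_fD_f=I-\Pi_f$.

\subsection{Closed range}
The next proof follows the method of Shaw \cite{Sh} and Kohn \cite{Ko}. We give it because the uniformity matters.

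\begin{proposition}\label{P:closed}
We have $\|u-\Pi_fu\|\lesssim\|D_fu\|$, and $K_f\colon S^{-2}\to L^2$ is uniformly bounded. For $f=0$ and every $m$, the maps $\Pi\colon S^m\to S^m$ and $K\colon S^m\to S^{m+2}$ are uniformly bounded, and so are their iterated commutators with $T$.
\end{proposition}

\begin{proof}
Write $X=\widehat X_f$. Let $E$ be $T^{1,0}X$ or its Serre dual, with the metric multiplied by $e^{-C\psi}$. For large $C$, the Morrey--Kohn--H\"ormander identity bounds the $\db$-Neumann Laplacian $\Box$ from below on $E$-valued $(0,1)$-forms. Kohn's local estimates \cite{FK} then give $\|\alpha\|_{W^1(X)}\lesssim\|\Box\alpha\|_X$.

Given a smooth section $s$ of $E$, put $\alpha=\Box^{-1}\db s$ and $s_1=\db^*\alpha$. Then $s-s_1$ is holomorphic and $\|s_1\|_X\lesssim\|\db s\|_X$. We claim that
\begin{equation}\label{traceest}
\|s_1\|_{\partial X}\lesssim\|\db s\|_X .
\end{equation}
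Let $\nu$ be a $(1,0)$ field that is the unit normal along $\partial X$, and let $V=i(\nu-\bar\nu)$, which is tangent to $\partial X$. The divergence theorem for $|s_1|^2\nu$ gives
\[
\|s_1\|_{\partial X}^2\lesssim|\la\nabla_Vs_1,s_1\ra|+\|\db s\|_X^2 .
\]
Moreover,
\[
\la\nabla_Vs_1,s_1\ra=\la\nabla_V\db s,\alpha\ra+\la[\db,\nabla_V]s_1,\alpha\ra .
\]
Integration by parts bounds this by a multiple of $(\|\db s\|_X+\|s_1\|_{\partial X})\|\alpha\|_{W^1}$. This proves \eqref{traceest}.

Let $\mu$ be a functional of norm one on $L^2(\partial X,T^{1,0}X)$ that annihilates the holomorphic fields. By \eqref{traceest} and the Hahn--Banach theorem, there is a $T^*X$-valued $(2,1)$-form $\Psi$ with $\|\Psi\|_X\lesssim1$ such that $\mu(\xi)=\int_X\Psi\wedge\db\xi$ for all smooth $\xi$. Testing with compactly supported $\xi$ shows that $\db\Psi=0$. So $\Psi$ is an $L^2$ limit of forms $\db s_n$ with $s_n$ smooth. By \eqref{traceest} for the Serre dual, we may assume $\|s_n\|_{\partial X}\lesssim1$. Stokes' theorem gives
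\[
|\mu(\xi)|=\lim\Big|\int_{\partial X}s_n\wedge\db_b\xi\Big|\lesssim\|\db_b\xi\| .
\]
Taking $\xi=\xi_u$ proves the first assertion. The same estimate for $D_f^*$ follows by duality.

Recall that $\bar Z$ is microlocally maximally hypoelliptic away from one half of the characteristic cone, and $Z$ away from the other half \cite{HN}. Use $D$ away from the first half and $DD^*$ near it. This gives the local estimate
\[
\|D^*\alpha\|_{m+2}\lesssim\|DD^*\alpha\|_m+\|D^*\alpha\|+\|\alpha\|,\qquad m\ge0,
\]
and the same with $D$ and $D^*$ interchanged. Its constant depends on finitely many derivatives of the coefficients. Combined with the $L^2$ estimates, it shows that $K$ and $K^*$ map $S^m$ to $S^{m+2}$ for $m\ge0$. The case $m=0$ is uniform in $f$. The remaining mapping properties follow by duality and interpolation.

Finally, let a dot denote the commutator with $T$. Since $T$ preserves the contact structure, $\dot D$ again has order two. The usual formulas for the derivative of a partial inverse read
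\begin{align*}
\dot\Pi&=-K\dot D\Pi-\Pi\dot D^*K^*,\\
\dot K&=-K\dot DK+KK^*\dot D^*(I-DK)+\Pi\dot D^*K^*K .
\end{align*}
The last assertion follows by induction.
\end{proof}

\begin{lemma}\label{L:Korn}
If $h\in\ker D$ on $M_N$, then $\|h\|\lesssim\|\re h\|$.
\end{lemma}

\begin{proof}
On real functions, $\re D^*D$ satisfies $\|g\|_{m+4}\lesssim\|\re D^*Dg\|_m+\|g\|$; see \cite{CL95,HN}. Suppose that its lowest eigenvalue tends to zero along a sequence of $N$, with unit eigenfunctions $g_N$. These are bounded in every $S^m$, and $\|Dg_N\|_2\to0$ by interpolation. Any local limit on $M_\infty$ is an element of $\fg$ fixed by $\Gamma$. It is zero, since only the scalar rotations commute with $G_8$, and they do not commute with $R$. So $g_N\to0$ locally. Lemma \ref{L:hardy}(a), applied to cutoffs of $g_N$ in the fillings, now gives $\|g_N\|\to0$, a contradiction.

The inverse of $\re D^*D$ is thus uniformly bounded from $L^2$ to $S^4$. By duality, $\|g\|\lesssim\|Dg\|_{-2}$ for real $g$. Apply this to $g=\im h$, for which $Dg=iD\re h$.
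\end{proof}

\subsection{Coercivity}
For real $v$, let $L_fv$ be the variation of $\cO_f$ under the deformation $D_f(iv)$. The operator $L_f$ has order eight. Let $\Delta$ be one plus the sub-Laplacian of $M_N$, and put
\[
\cA_f=L_f+\re\Pi\Delta^4\Pi,\qquad
\mathfrak a(v)=H(D(iv))+\la\Delta^4\Pi v,\Pi v\ra .
\]
Here $\Pi$, $D$ and $H$ belong to $M_N$. Let $\cA$ be the self-adjoint operator of the form $\mathfrak a$. From $\cO=-iD^*Q$ and (ii),
\begin{equation}\label{close}
\la\cA_fv,v\ra=\mathfrak a(v)+O(N^{-2}+\delta)\|v\|_4^2 .
\end{equation}

\begin{lemma}\label{L:Garding}
We have $\|v\|_4^2\le C\mathfrak a(v)+C\|v\|^2$. Moreover, let $y=\cA_fv$, or let $f=0$ and $y=(\cA-\lambda)v$ with $\lambda$ bounded. Then $v$ is smooth if $y$ is, and for a fixed $d_0$ and all $s$,
\begin{equation}\label{tame}
\|v\|_{(s)}\le C_s\|y\|_{(s+d_0)}+C_s(1+|f|_{s+d_0})(\|y\|+\|v\|).
\end{equation}
\end{lemma}

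\begin{proof}
Take a partition $\sum\chi_i^2=1$ subordinate to contact charts in which the CR structure is $O(N^{-2})$-close to that of $S^3$. Apply Lemma \ref{L:sphere} to each $\chi_iv$. The terms $H(D(i\chi_iv))$ add up to
\[
H(D(iv))+O(\|v\|_4\|v\|_3+N^{-2}\|v\|_4^2).
\]
To estimate the projections, write $v=\Pi v+D^*K^*v$. The function $\chi_iD^*K^*v$ lies in the range of the sphere's operator $D^*$, up to an error. The $S^4$ norm of this error is bounded by the local value of $\|K^*v\|_5+N^{-2}\|K^*v\|_6$. By Proposition \ref{P:closed}, these errors contribute $O(\|v\|_3^2+N^{-4}\|v\|_4^2)$ in total. Interpolation gives the first inequality. By \eqref{close}, it also holds for the form of $\cA_f$.

Apply that inequality to $T^jv$, using difference quotients along the Reeb flow if necessary. The iterated commutators of $L_f$ with $T$ have order eight, and those of $\Pi$ are bounded on $S^4$. So for a fixed $d_1$,
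\[
\|T^jv\|_4\lesssim\|T^jy\|_{-4}+\sum_{i=1}^j(1+|f|_{i+d_1})\|T^{j-i}v\|_4,\qquad j\ge1 .
\]
Induction and interpolation give
\[
\|T^jv\|_4\lesssim\|y\|_{(j)}+(1+|f|_{j+d_1})(\|y\|+\|v\|).
\]
The same bound holds for $\|T^jh\|_{-4}$, where $h=\Pi\Delta^4\Pi v$. Since $Dh=0$ and the system $(D,T^2)$ is elliptic, this bounds all Sobolev norms of $h$, with a fixed loss of derivatives. Finally, $v$ solves the differential equation $L_fv=y-\re h$, or its analogue for $\cA-\lambda$. The system $(L_f,T^8)$ is elliptic, so the usual tame elliptic estimates give \eqref{tame}.
\end{proof}

\begin{proposition}\label{P:coercive}
For large $N$ and small $\delta$, we have $\la\cA_fv,v\ra\gtrsim\|v\|_4^2$ for all real $v$ on $M_N$.
\end{proposition}

\begin{proof}
By \eqref{close} and Lemma \ref{L:Garding}, it suffices to bound the lowest eigenvalue $\lambda_N$ of $\cA$ from below by a positive constant. Suppose instead that $\limsup\lambda_N\le0$ along a sequence, and let $v_N$ be unit eigenfunctions. By Lemma \ref{L:Garding} they are bounded in every Sobolev norm. We may assume that they converge smoothly on compact sets to a function $v$ on $M_\infty$, all of whose Sobolev norms are finite. Put $\phi_N=D(iv_N)$ and $\phi=D(iv)$.

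\emph{Step 1: the limit.} Let $\chi^2+\tilde\chi^2=1$, where $\chi$ and $\tilde\chi$ are fixed functions of $t/\tau$, with $\chi=1$ for $t\le\tau$ and $\chi=0$ for $t\ge2\tau$. Then
\[
H(\phi_N)=H(\chi\phi_N)+H(\tilde\chi\phi_N)+O(1/\tau).
\]
The tensor $\tilde\chi\phi_N$ is supported in the fillings, so $H(\tilde\chi\phi_N)\ge0$ by Lemma \ref{L:sphere}. Let first $N$ and then $\tau$ tend to infinity. Using \eqref{Hpos}, we get $\liminf H(\phi_N)\ge H(\phi)\ge0$. Since $\mathfrak a(v_N)=\lambda_N$, it follows that
\[
H(\phi_N)\to0,\qquad\|\Pi v_N\|\to0,\qquad H(\phi)=0 .
\]
By \eqref{Hpos} again, $Q'\phi=0$. Proposition \ref{P:rigid} gives $\phi=Dg$ with $g$ real on $M_\infty$.

\emph{Step 2: the fillings.} Let $\chi_0$ be compactly supported and equal to $1$ for $t\le t_0+6$. Then $\phi_N-D(\chi_0g)$ tends to zero smoothly on $t\le t_0+5$. Its $H$-value also tends to zero, because $Q'D(\chi_0g)=0$ on $M_\infty$. Up to an error tending to zero in $S^2$, it therefore equals a tensor $\phi_N'$ supported in $t\ge t_0+4$, and $H(\phi_N')\to0$. Apply Lemma \ref{L:hardy}(b) to the lift of $\phi_N'$ in each filling, and divide both sides by $N_j$. This gives real functions $g_N$ on the fillings with $\phi_N'-Dg_N\to0$ in $L^2(\{t>t_0+1\})$.

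We must extend $g_N$ to $M_N$. On the shell $t_0+1<t<t_0+4$ we have $Dg_N\to0$. Conjugate by elements of $G_0$ so that $\sigma=\sigma_{N_j}$ converges to a parabolic element conjugate to $\gamma_j$, and the shells converge. Fix a connected set $U'$, relatively compact in the shell, that contains a fundamental domain for $t_0+2\le t\le t_0+3$ and its image under $\sigma$. By \eqref{localKorn} there are $\eta_N\in\fg$ with $g_N-\eta_N\to0$ in $S^2(U')$. Hence $(\Ad\sigma-1)\eta_N\to0$.

The centralizers in $\fg$ of $\sigma_{N_j}$ and of the regular unipotent element $\gamma_j$ all have dimension two. The nonzero singular values of $\Ad\sigma-1$ thus stay away from zero, and we may take $\eta_N$ to be $\sigma$-invariant. Now cut off $g_N-\eta_N$ between $t_0+2$ and $t_0+3$, and add $\chi_0g$. We obtain real functions $\tilde g_N$ on $M_N$ with
\[
\|D(iv_N-\tilde g_N)\|\to0 .
\]

\emph{Step 3: the contradiction.} By Proposition \ref{P:closed}, $v_N=\im h_N+o(1)$ in $L^2$ for some $h_N\in\ker D$. By Lemma \ref{L:Korn}, $\|h_N\|$ is bounded. Hence
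\[
1=\la v_N,\im h_N\ra+o(1)\le\|\Pi v_N\|\,\|h_N\|+o(1)\to0 ,
\]
which is absurd.
\end{proof}

\section{The obstruction flat boundaries}\label{S:proof}

Let $\mathcal F(f)$ be the obstruction function of $M_f$, pulled back by the graph map. This is a nonlinear differential operator of order eight (in the ordinary sense), with uniformly smooth coefficients. It has an approximate inverse in the sense of Zehnder \cite{Ze}.

\begin{lemma}\label{L:step}
If $|f|_d\le\delta$, there is a smooth real function $k$ on $M_N$ with
\[
|k|_8\lesssim N^{1/2}|\mathcal F(f)|_d,\qquad|k|_s\le C_sN^{1/2}(1+|f|_{s+d})\quad\text{for all }s,
\]
\[
\|\mathcal F(f)+\mathcal F'(f)k\|\lesssim|\mathcal F(f)|_d^2 .
\]
\end{lemma}

\begin{proof}
By Proposition \ref{P:coercive} and the Lax--Milgram lemma, we can solve $\cA_fv=-\cO_f$ with $\|v\|\lesssim\|\cO_f\|$. Let $k$ be the variation of the graph that has normal velocity $v$. For large enough $d$, the two bounds on $k$ follow from \eqref{tame} and \eqref{sobolev}.

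Up to the identifications, $\mathcal F(f)+\mathcal F'(f)k$ differs from $\cO_f+L_fv$ by a bilinear differential expression in $\cO_f$ and $v$. The $L^2$ norm of any such expression of fixed order is $O(|\mathcal F(f)|_d^2)$, again by \eqref{tame}. It remains to estimate
\[
\cO_f+L_fv=-\re h,\qquad h=\Pi\Delta^4\Pi v\in\ker D .
\]

Let $u\in\ker D_f$ be smooth. Extend $\xi_u$ off $M_f$ so that it is holomorphic to infinite order along $M_f$, and differentiate \eqref{cokernel} along the motion with normal velocity $v$. This gives $\int(L_fv)u=-\int\cO_f\dot u$, where $\dot u$ is a bilinear differential expression in $v$ and $u$. Move all derivatives off $u$ by integration by parts, and use \eqref{cokernel} once more. We get
\[
|\la\re h,\re u\ra|\lesssim|\mathcal F(f)|_d^2\,\|u\| .
\]
Take $u=\Pi_fh$. By Proposition \ref{P:closed},
\[
\|h-u\|=\|K_f(D_f-D)h\|\lesssim\delta\|h\|,
\]
and $\|h\|\lesssim\|\re h\|$ by Lemma \ref{L:Korn}. For small $\delta$ we conclude that $\|\re h\|\lesssim|\mathcal F(f)|_d^2$.
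\end{proof}

\subsection{The iteration. Proof of Theorem \ref{T:main}}
By (ii), $|\mathcal F(0)|_d\le\eps_0:=CN^{-2}$. Put
\[
\eps_{n+1}=\eps_n^{6/5},\qquad\mu_n=\eps_n^{-1/(4d)},
\]
and note that $N^{1/2}\lesssim\eps_n^{-1/4}$. Let $J_\mu$ be the usual smoothing operators at scale $1/\mu$, constructed on the smooth cover and averaged over the deck group. Starting from $f_0=0$, put
\[
f_{n+1}=f_n+J_{\mu_n}k_n,
\]
where $k_n$ is given by Lemma \ref{L:step} for $f=f_n$. Fix a large $s$. We show by induction that, for large $N$,
\begin{equation}\label{induction}
|f_n|_d\le\delta,\qquad|\mathcal F(f_n)|_d\le\eps_n,\qquad1+|f_n|_s\le\eps_n^{-3}.
\end{equation}

Lemma \ref{L:step} gives $|f_{n+1}-f_n|_8\lesssim\eps_n^{3/4}$ and $|f_{n+1}-f_n|_d\lesssim\eps_n^{1/2}$. For every $s'\ge d$ it also gives
\begin{equation}\label{growth}
1+|f_{n+1}|_{s'}\le C_{s'}\eps_n^{-1/2}(1+|f_n|_{s'}).
\end{equation}
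So the first and third inequalities in \eqref{induction} persist. If $s$ is large enough, the smoothing error satisfies
\[
|k_n-J_{\mu_n}k_n|_8\lesssim\mu_n^{-(s-d-8)}\eps_n^{-13/4}\le\eps_n^2 .
\]
Taylor's formula and the last estimate of Lemma \ref{L:step} then give $\|\mathcal F(f_{n+1})\|\lesssim\eps_n^{3/2}$. We also have $\|\mathcal F(f_{n+1})\|_{(s-8)}\lesssim\eps_n^{-4}$. With $\vartheta=(d+2)/(s-8)$, interpolation and \eqref{sobolev} yield
\[
|\mathcal F(f_{n+1})|_d\lesssim\eps_n^{-1/4+3(1-\vartheta)/2-4\vartheta}.
\]
The exponent tends to $5/4>6/5$ as $s\to\infty$. This closes the induction once $s$, and then $N$, is large.

By \eqref{growth}, $|f_n|_{s'}\le C'_{s'}\eps_n^{-3}$ for every $s'$. Interpolating with $|f_{n+1}-f_n|_0\lesssim\eps_n^{3/4}$, we see that $f_n$ converges in $C^\infty$ to a function $f$ with $\mathcal F(f)=0$. Thus $M_f$ is obstruction flat. By Proposition \ref{P:nonspherical}, it is not spherical.

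Let $Y$ be the finite cover of $Y_N$ from Proposition \ref{P:nonspherical}, and let $X\Subset Y$ be the preimage of $\widehat X_f$. It remains to show that $Q$ vanishes on no open subset of $\partial X$. By Section \ref{S:sphere}(1), the operator $\db_b$ on vector fields is equivalent, through differential operators, to the sum of $D$ and an invertible bundle map. Passing to transposes, the equation $D^*Q=0$ says that $\bar Q$ is a component of a CR section of the Serre dual of $T^{1,0}Y$. The other component is obtained from $\bar Q$ by differentiation. This section extends holomorphically to $X$. If $Q$ vanished on an open set, the section would vanish identically, and $\partial X$ would be spherical. This completes the proof. \qed

\section{Concluding remarks}\label{S:concluding}

Curry and Ebenfelt \cite{CE2} proved that $\int u^2|Q|^2=0$ for every $u\in\ker D$ on a compact obstruction flat CR three-manifold. So, although our domains are Stein, no holomorphic vector field on them satisfies the approximate tangency condition of \cite{CE2}. That hypothesis cannot be removed for Stein surfaces.

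Gromov asked whether every parallelizable Stein manifold immerses holomorphically in the Euclidean space of the same dimension; see \cite{Imm} for recent work on this problem. A positive answer for the surface $Y$ would turn $\partial X$ into a compact immersed hypersurface of $\bC^2$ that is obstruction flat and nowhere spherical. A proof of the conjecture for general domains in $\bC^2$ would then have to use embeddedness, as Alexandrov's theorem on surfaces of constant mean curvature does.

Our construction depends on an overdetermined representation problem, and hence on a large fundamental group. This suggests a sharper question: {\it is there a simply connected strictly pseudoconvex Stein surface, other than the ball, with obstruction flat boundary?}

\end{document}
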